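\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\wt}{\widetilde}
\newcommand{\hT}{\widehat T}
\newcommand{\fix}{\mathrm{Fix}}

\title[Incommensurable $\R$-covered Anosov flows]{Infinitely many incommensurable $\R$-covered Anosov flows on a $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed hyperbolic $3$-manifold has a finite cover $N$ such that $N\times S^1$ carries infinitely many $\R$-covered Anosov flows, no two of which become orbit equivalent on finite covers. They can already be told apart by the topology of their unstable leaf spaces. The flows come from a new family of self-crossing Cannon--Thurston maps, one for each primitive binary word. As a further application, $\pi_1(N)$ has infinitely many minimal hyperbolic-like actions on the line that are neither projective nor induced by an Anosov flow on a $3$-manifold.
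\end{abstract}

\maketitle

\section{Introduction}

\subsection{Finiteness of $\R$-covered Anosov flows}
An Anosov flow is \emph{$\R$-covered} if its weak stable foliation, lifted to the universal cover, has leaf space $\R$. In dimension three these flows are very constrained. Barbot \cite{Bar} and Fenley \cite{Fen} showed that there are only two models for their bifoliated orbit space, the product plane and the skew strip. Barthelm\'e and Mann \cite{BM} proved that such a flow is determined by the free homotopy classes of its periodic orbits. They deduced, with Bowden, that a closed $3$-manifold has finitely many contact Anosov flows up to orbit equivalence, and Marty's theorem \cite{Mar} extends this to all $\R$-covered flows. On hyperbolic $3$-manifolds, finiteness has now been proved for all Anosov flows by Bowden--Colin \cite{BC} and Gabai--Li \cite{GL}.

In higher dimensions, Verjovsky's conjecture predicted that every codimension one Anosov flow is a suspension. It was recently disproved by Fenley, Mann and Potrie \cite{FMP}, who built $\R$-covered flows on circle bundles over hyperbolic $3$-manifolds. They also found products $N\times S^1$ with infinitely many Anosov flows up to orbit equivalence. A product covers itself with every degree, however, so the lifts of a single flow can already form an infinite family. The natural form of the finiteness problem in dimension four thus asks for finiteness up to finite covers. Call two flows \emph{commensurable} if they have orbit equivalent lifts to finite covers. We show that finiteness fails in this form too, over a finite cover of every closed hyperbolic $3$-manifold.

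Define the \emph{branching number} of an Anosov flow to be the supremum of the cardinalities of sets of pairwise non-separated points in the leaf space of its lifted weak unstable foliation. This is a commensurability invariant of $\R$-covered flows, and in dimension three it always equals $1$ for them.

\begin{theorem}[Failure of finiteness up to finite covers]\label{thm:main}
Every closed hyperbolic $3$-manifold has a finite cover $N$ with the following property. There are an integer $p\ge4$ and a constant $c_0>0$ such that, for every $m\ge1$, the manifold $N\times S^1$ carries at least $c_0\,2^m/m$ pairwise incommensurable smooth $\R$-covered Anosov flows with branching number $pm$.
\end{theorem}

In particular, infinitely many different models for the orbit space occur on one manifold. Every closed manifold with $\HH^3\times\R$ geometry is finitely covered by a product \cite[Chapter 9]{Hil}, so we obtain the following.

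\begin{corollary}
Every closed $4$-manifold with $\HH^3\times\R$ geometry has a finite cover with infinitely many pairwise incommensurable Anosov flows.
\end{corollary}

We have not found even the existence of one such flow in the literature in this generality. The circle action of a fibration has nonzero real Euler class, so the bundle that \cite{FMP} associates to it is not virtually a product.

\subsection{Cannon--Thurston maps}
Let $N$ be a closed hyperbolic $3$-manifold. Following \cite{FMP}, a \emph{Cannon--Thurston map} for an action of $\pi_1(N)$ on the circle is a continuous equivariant map $S^1\to S^2=\partial\HH^3$. The original examples \cite{CT} come from fibrations. Calegari and Loukidou \cite{CL} proved that the \emph{CaTherine wheels}, a class of such maps sending closed arcs to closed disks, correspond to pseudo-Anosov flows without perfect fits. By \cite{GL}, there are finitely many of these flows on $N$. General Cannon--Thurston maps turn out to be much more abundant.

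\begin{theorem}\label{thm:CT}
Let $N$ and $p$ be as in Theorem \ref{thm:main}. For every $m\ge1$ there is a minimal action of $\pi_1(N)$ on the circle, with Euler class zero, whose Cannon--Thurston map is one-to-one over almost every point of $S^2$ and has largest fiber of cardinality exactly $pm$.
\end{theorem}

Fenley, Mann and Potrie showed that a Cannon--Thurston map for a minimal action has fibers of bounded size \cite[Corollary 1.5]{FMP}. By Theorem \ref{thm:CT}, the bound cannot depend on $N$ alone, even for maps that do not factor through a covering of the circle.

The idea is as follows. The classical Cannon--Thurston curve walks once around a tree, the leaf space of an invariant foliation of the monodromy. At a singular leaf it explores the branches in their cyclic order. We let the walk go around $m$ times, and change the order of two branches from one round to the next. Branch points are dense in every arc of the tree, so most such changes would destroy continuity. But an arc passes between two \emph{non-adjacent} branches at only finitely many points, and the order of non-adjacent branches can therefore be changed freely. To use this on a fixed $4$-manifold we need a singularity with at least four prongs, and a way to make the Euler class vanish. We show that both are available in a finite cover.

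Making a circle from a tree by ordering its branches goes back at least to Calegari--Dunfield \cite{CD}. The closest earlier idea is the \emph{recalibration} of Boyer, Gordon and Hu \cite{BGH}, who change the cyclic orders at singular leaves and so change the Euler class; our case $m=1$ is of this kind. See also Zung \cite{Zung} for actions on the line built from such leaf spaces. The new ingredient is that the orders depend on time. The passage from Cannon--Thurston maps to smooth flows is due entirely to \cite{FMP}.

\subsection{Application: hyperbolic-like actions}
An action on $\R$ commuting with $s\mapsto s+1$ is \emph{hyperbolic-like} \cite{BM} if every nontrivial element with a fixed point has just two fixed points modulo $1$, an attractor and a repeller. Barthelm\'e and Mann proved that a minimal hyperbolic-like action of a nonabelian group is determined by which elements have fixed points. The motivating examples are the actions on the leaf spaces of skew Anosov flows, and there are projective examples in $\wt{\mathrm{PSL}}(2,\R)$. These are far from all, even for closed $3$-manifold groups.

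\begin{theorem}\label{thm:hyplike}
Let $N$ be as in Theorem \ref{thm:main}. Then $\pi_1(N)$ has infinitely many minimal hyperbolic-like actions, distinct up to conjugacy and automorphisms, none of which is conjugate into $\wt{\mathrm{PSL}}(2,\R)$ or to the leaf space action of an Anosov flow on a closed $3$-manifold.
\end{theorem}

Our results fall short of a classification, and we leave the following open.

\begin{question}
Is every codimension one Anosov flow in dimension at least four $\R$-covered? Does every such flow that is not a suspension come from a Cannon--Thurston map?
\end{question}

\subsection{Outline of the article}
Section \ref{sec:balanced} produces the finite cover $N$. Section \ref{sec:walks} constructs the walks and proves Theorem \ref{thm:CT}. Theorems \ref{thm:main} and \ref{thm:hyplike} are proved in Sections \ref{sec:flows} and \ref{sec:hyplike}.

\section{Balanced fibrations}\label{sec:balanced}

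\subsection{Fibered hyperbolic $3$-manifolds}\label{sec:background}
Let $N$ be the mapping torus of an orientation-preserving pseudo-Anosov map $h$ of a closed oriented surface $S$. Let $X$ be the universal cover of $S$, with the singular flat metric of $h$. Then $\Gamma=\pi_1(N)$ is the group of all lifts of powers of $h$, and it acts on the circle $\partial X$. We write $\nu\colon\Gamma\to\Z$ for the fibration class, and $\gamma^\pm\in S^2$ for the attracting and repelling points of $\gamma\neq1$.

A horizontal or vertical \emph{leaf} of $X$ is either a line with no singular point, or the union of the $p(x)\ge3$ prongs at a singular point $x$. Leaves are convex. We use the following standard facts; see \cite{FLP,CT} for the first two and \cite{CL} for the third.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Distinct leaves, of either kind, have no common endpoint in $\partial X$. No nontrivial element of $\pi_1(S)$ preserves a leaf. Hence the points that are not endpoints of leaves are dense in $\partial X$.
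\item\label{F2} There is a continuous equivariant surjection $\psi\colon\partial X\to S^2$. Two distinct points have the same image if and only if they are endpoints of the same horizontal or vertical leaf.
\item\label{F3} The image under $\psi$ of a nondegenerate closed arc is a closed disk.
\end{enumerate}

Let $N^\circ$ be the complement of the singular orbits of the suspension flow. Let $\omega\colon\pi_1(N^\circ)\to\Z/2$ record whether a loop reverses the transverse orientation of the horizontal foliation. On the meridian of a singular orbit, $\omega$ is the parity of the number of prongs.

\begin{definition}
The fibration is \emph{balanced} if $h$ fixes every singularity and every prong, and $\omega$ lifts to a homomorphism $u\colon\pi_1(N^\circ)\to\Z$ with $|u(\mu)|\le1$ for every meridian $\mu$.
\end{definition}

\begin{proposition}\label{prop:balanced}
Every closed hyperbolic $3$-manifold has a finite cover with a balanced fibration in which some singularity has at least four prongs.
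\end{proposition}

By Agol's theorem \cite{AgolVH} we may assume, for the rest of this section, that our manifolds are oriented and have compact special fundamental group. Then each quasiconvex subgroup is a retract of a finite index subgroup containing it \cite{HW}. We also use two outputs of the Kahn--Markovic construction \cite{KM}, both found in Sun's paper \cite{Sun}. They hold in every closed hyperbolic $3$-manifold.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} For small $\epsilon$ and all sufficiently large $R$, every closed geodesic, primitive or not, with complex length within $\epsilon$ of $R$ is homotopic to a simple closed curve on an immersed closed orientable quasi-Fuchsian surface.
\item\label{K2} For every $n\ge2$ there is a $\pi_1$-injective map into the manifold from a complex of the following kind: take a compact connected orientable surface $P$ with boundary and $\chi(P)<0$, and wrap each boundary component $n$ times around a circle.
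\end{enumerate}

Every nontrivial element has arbitrarily high powers with rotation angle near $0$. So \ref{K1} applies to some power of it.

\subsection{Singularities with many prongs}

\begin{lemma}\label{lem:prongs}
For every $k\ge3$, every closed hyperbolic $3$-manifold has a finite cover with a fibration in which some singularity has at least $k$ prongs.
\end{lemma}

\begin{proof}
Apply \ref{K2} with $n=2k$. An $n$-fold cover of the complex is a book $B$, made of copies $P_1,\dots,P_{2k}$ of $P$ with their boundaries identified. The subgroup $\pi_1(B)$ is not a surface group, so it is not a virtual fiber. It is therefore quasiconvex, by tameness and the covering theorem (see \cite[Chapter 4]{AFW}). Thus $\partial\wt B$ embeds in $S^2$.

Let $\gamma$ represent a boundary component of $P$. Its axis cuts $\wt B$ into $2k$ pieces, one for each page. Their limit sets meet only in $\gamma^\pm$. For $i\ne j$, the points $\gamma^\pm$ cut the limit circle of $P_i\cup P_j$ into two open arcs. Let $\kappa_{ij}$ be the one on the side of $P_i$. Arcs with different first index are disjoint. Arcs with the same first index meet, in the limit set of $\pi_1(P_i)$. So the pages have a well-defined cyclic order around the axis, and we number them in this order.

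For $1\le j\le k$, let $\Sigma_j$ be the closed oriented surface $P_{2j-1}-P_{2j}$. Call the two arcs of its limit circle $\kappa_{2j-1}$ and $\kappa_{2j}$.

\smallskip\noindent\textbf{Step 1: a fibration for which all the $\Sigma_j$ are extremal.}
Let $z=\sum_j[\Sigma_j]$. Folding the odd pages onto $P_1$ and the even pages onto $P_2$ sends $z$ to $k[\Sigma_1]$. So the Gromov norm of $z$ in $B$ is $2\sum_j|\chi(\Sigma_j)|$. It has the same norm in a finite cover of the manifold whose group retracts onto $\pi_1(B)$.

By Agol's criterion \cite[Theorem 5.1]{AgolRFRS}, there is a further finite cover $N$ in which the transfer $z'$ of $z$ lies in the closure of a fibered cone. Choose a fibration in this cone, and use the notation of Section \ref{sec:background} for it.

Transfer multiplies the Gromov norm by the degree, and the Thurston norm is half the Gromov norm \cite{Gab}. So the Thurston norm of $z'$ is the sum of $|\chi(\Sigma')|$ over all elevations $\Sigma'$ of the $\Sigma_j$. On the closed fibered cone, the Thurston norm is, up to sign, evaluation of the Euler class of the fibration \cite{Thu}. This is the Euler class of the action on $\partial X$. Hence the Milnor--Wood inequality is an equality for every elevation, always with the same sign.

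Let $G_j=\pi_1(\Sigma_j)\cap\pi_1(N)$. By Matsumoto's theorem \cite{Mat}, the action of $G_j$ on $\partial X$ is semi-conjugate to its Fuchsian action. So, for a suitable orientation of $\partial X$, there are continuous monotone degree one $G_j$-equivariant maps
\[
\pi_j\colon\partial X\to\partial\wt\Sigma_j\subset S^2 .
\]

\smallskip\noindent\textbf{Step 2: $\gamma$ has at least $2k$ fixed points.}
Replace $\gamma$ by a power lying in $\pi_1(N)$. For $i\in\{2j-1,2j\}$ let $J_i=\pi_j^{-1}(\kappa_i)$. This is a $\gamma$-invariant open arc without fixed points, so it is a component of $\partial X\smallsetminus\fix(\gamma)$. By the choice of orientations of the $\Sigma_j$, the element $\gamma$ moves points one way on the odd $J_i$ and the other way on the even $J_i$. So arcs of different parity are distinct.

We claim that $\psi(J_i)\supset\kappa_i$. The set where $\psi=\pi_j$ is closed and $G_j$-invariant. It is nonempty: if $1\ne g\in G_j$ and both $\psi(\xi)$ and $\pi_j(\xi)$ differ from $g^-$, it contains any limit point of $g^n\xi$ as $n\to+\infty$. By minimality, its image under $\pi_j$ is the whole limit circle. This proves the claim.

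Suppose that $J_i=J_{i'}$ for distinct $i,i'$ of the same parity. By \ref{F3}, $D=\psi(\overline{J_i})$ is a closed disk. It contains the Jordan curve $\kappa_i\cup\kappa_{i'}\cup\{\gamma^\pm\}$, and hence one of its sides. That side contains an arc $\kappa_l$ of the other parity. So $\psi(J_l)$ meets the interior of $D$. But $J_l$ is disjoint from $\overline{J_i}$, so by \ref{F1} and \ref{F2} a dense subset of $J_l$ is mapped outside $D$. This is a contradiction.

Thus the $J_i$ are distinct, and $\gamma$ has at least $2k$ fixed points in $\partial X$. They all map to $\gamma^\pm$, so some fiber of $\psi$ has at least $k$ points. By \ref{F2}, some leaf has at least $k$ prongs.
\end{proof}

\subsection{Balancing the singular orbits}

\begin{lemma}\label{lem:link}
Let $L$ be a link with homotopically nontrivial components in a closed hyperbolic $3$-manifold. In some finite cover, the components of the full preimage of $L$ can be oriented so that their sum is zero in integral homology.
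\end{lemma}

\begin{proof}
Call a link \emph{good} if it satisfies the conclusion. By transfer, the conclusion persists in further covers. So a union of good knots is good, and a knot is good if all the components of its preimage in some finite cover are good. We may thus assume that $L$ is a knot, represented by $\gamma$.

By \ref{K1}, some power $\gamma^n$ is a simple closed curve on a quasi-Fuchsian surface. Since cyclic subgroups are separable, there is a finite regular cover whose group meets $\langle\gamma\rangle$ in a subgroup of $\langle\gamma^n\rangle$. The deck group permutes the components over $L$ transitively, so it suffices to treat one of them. After elevating the surface, we may therefore assume that $\gamma$ itself is a simple closed curve on a quasi-Fuchsian surface $\Sigma$. Write $\Gamma$ for the fundamental group of the manifold.

If $\gamma$ separates $\Sigma$, it is null-homologous. Otherwise, take the double cover of $\Sigma$ defined by intersection with $\gamma$ modulo $2$. The two lifts of $\gamma$ cobound a subsurface there. Choose a finite index subgroup $H<\Gamma$ that retracts onto $\pi_1(\Sigma)$. The retraction extends the double cover to an index two subgroup $H_0<H$. In the cover given by $H$, the knot $L$ has a degree one lift $L_0$. The two lifts of $L_0$ to the cover given by $H_0$ are homologous, so they can be oriented to have sum zero.

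Let $\Gamma_1<H_0$ be normal of finite index in $\Gamma$, and use bars for images in $G=\Gamma/\Gamma_1$. In the cover given by $\Gamma_1$, the components over $L$ form the $G$-set $G/\langle\bar\gamma\rangle$. Those over $L_0$ form the subset $\bar H/\langle\bar\gamma\rangle$, and by transfer they can be oriented to have sum zero. Since $\gamma\in H$, the translates of this subset partition $G/\langle\bar\gamma\rangle$. Orient each translate using one deck transformation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balanced}]
Start with the fibration of Lemma \ref{lem:prongs} for $k=4$. It lifts to every finite cover, with the same numbers of prongs. Apply Lemma \ref{lem:link} to the singular orbits with an odd number of prongs. Intersection with a Seifert surface then gives $u\colon\pi_1(N^\circ)\to\Z$, equal to $\pm1$ on their meridians and to $0$ on the other meridians. The class $u-\omega$ modulo $2$ vanishes on all meridians. It therefore comes from $H^1(N;\Z/2)$, and dies in a cover of degree at most two. Finally, pass to a cyclic cover to replace $h$ by a power fixing all singularities and prongs.
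\end{proof}

\section{Walks on the leaf space: Proof of Theorem \ref{thm:CT}}\label{sec:walks}

From now on, $N$ and $u$ are given by Proposition \ref{prop:balanced}, and $p\ge4$ is the largest number of prongs.

\subsection{The tree and its compactification}
Let $T$ be the $\R$-tree of horizontal leaves of $X$. A \emph{direction} at $x\in T$ is a component of $T\smallsetminus\{x\}$, or equivalently of the complement of the leaf $x$ in $X$. There are two directions at a regular leaf, and $p(x)$ at a singular leaf. Two distinct directions are \emph{adjacent} if $x$ is regular or if they share a prong.

A \emph{finite subtree} is a connected union of finitely many nondegenerate arcs. Let $r_A\colon T\to A$ be the nearest point retraction onto a finite subtree $A$. Let $\hT$ be the inverse limit of all finite subtrees under these retractions, and write $z=(z_A)$ for its points. There is a cofinal sequence of finite subtrees, so $\hT$ is compact and metrizable. It contains $T$ as a dense subset, and $\Gamma$ acts on it by homeomorphisms.

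A direction $d$ at $x$ extends to the open set $\{z: z_A\in d\}$, where $A$ is any finite subtree containing $x$ and meeting $d$. We keep the name $d$ for this set. The directions at $x$ then partition $\hT\smallsetminus\{x\}$.

\begin{lemma}\label{lem:iota}
There is a continuous equivariant surjection $q\colon\partial X\to\hT$ sending the endpoints of each horizontal leaf $x$ to $x$, and making no other identifications. Hence $\psi=\iota\circ q$ for a continuous equivariant surjection $\iota\colon\hT\to S^2$. For $x\in T$ we have $\iota^{-1}(\iota(x))=\{x\}$. Over any point outside $\iota(T)$, the fibers of $\iota$ and $\psi$ have the same cardinality.
\end{lemma}

\begin{proof}
For a direction $d$ at a regular leaf, let $d^*$ be the opposite direction, and let $I(d)\subset\partial X$ be the open arc at infinity of $d$. Let $\mathcal G\subset\partial X\times\hT$ be the complement of the union of all the sets $I(d)\times d^*$. It is closed and invariant, and contains $(\xi,x)$ whenever $\xi$ is an endpoint of $x\in T$. So its two projections have dense image, and are onto.

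Two distinct points $z,z'\in\hT$ lie in opposite directions at uncountably many regular leaves. By \ref{F1}, a given $\xi$ is an endpoint of at most one of these leaves. So $(\xi,z)$ and $(\xi,z')$ are not both in $\mathcal G$. Thus $\mathcal G$ is the graph of a continuous surjection $q$.

Suppose $\xi\ne\xi'$ are not endpoints of one horizontal leaf. A geodesic joining them contains a non-horizontal segment, so uncountably many regular leaves separate $\xi$ from $\xi'$. Taking one that differs from $q(\xi)$ shows that $q(\xi)\ne q(\xi')$. The remaining statements follow from \ref{F1} and \ref{F2}.
\end{proof}

\subsection{Darts and schedules}
Let $X^\circ$ be $X$ without its singular points. The group $\pi_1(N^\circ)$ acts on $\wt{X^\circ}\times\Z$ by $g(y,n)=(gy,n+u(g))$. Let
\[
Y=(\wt{X^\circ}\times\Z)/\pi_1(X^\circ).
\]
This is a possibly disconnected $\Z$-cover of $X^\circ$. The group $\Gamma=\pi_1(N^\circ)/\pi_1(X^\circ)$ acts on it, commuting with $\Z$.

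Fix a transverse orientation of the horizontal foliation of $\wt{X^\circ}$, and multiply it by $(-1)^n$ on $\wt{X^\circ}\times\{n\}$. Since $u$ lifts $\omega$, this descends to a transverse orientation on $Y$. It is preserved by $\Gamma$ and reversed by $1\in\Z$.

An arc of $T$ is an \emph{edge} if its interior is the image of an open arc in $X^\circ$ transverse to the horizontal foliation. Subarcs of edges are edges. Any two points of $X$ are joined by finitely many horizontal and vertical segments, so every finite subtree can be subdivided into finitely many edges.

Two transversals defining the same edge are canonically homotopic along leaves in $X^\circ$. Indeed, at a singular leaf both cross the unique prong shared by the two directions that the edge uses. So the following definition does not depend on the transversal.

\begin{definition}
A \emph{dart} over an edge is a lift to $Y$ of a transversal defining it, directed by the transverse orientation. A \emph{slot} at $x\in T$ is the germ of a dart leaving $x$.
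\end{definition}

The group $\Z$ acts simply transitively on the darts over an edge. We write $\delta\mapsto\delta+1$ for the generator; the darts $\delta$ and $\delta+1$ run in opposite senses. If $s$ is a slot in the direction $d$, then the slots in the direction $d$ are the $s+2i$. The germs arriving at $x$ from $d$ are the $s+2i+1$.

If $d'$ is adjacent to $d$, there is an edge passing through $x$ from $d$ to $d'$. Along it, the arriving germ $s+1$ continues as a slot in the direction $d'$, which we denote by $s^{d'}$. From the definition,
\begin{equation}\label{eq:back}
(s+2)^{d'}=s^{d'}+2\qquad\text{and}\qquad (s^{d'})^{d}=s+2 .
\end{equation}

\begin{definition}
A \emph{schedule} is a choice, for every $x\in T$, of a linear order of type $\Z$ on the slots at $x$, such that $s<s^{d'}$ whenever $d'$ is adjacent to the direction of $s$.
\end{definition}

By \eqref{eq:back}, the condition says that the slots in two adjacent directions alternate:
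\[
\cdots<s<s^{d'}<s+2<s^{d'}+2<\cdots .
\]
In particular there is no choice at a regular leaf.

We now construct the schedules that we will use. Let $x$ be a singular leaf, with directions $d_0,\dots,d_{p(x)}=d_0$ in cyclic order. Pick a slot $s_0$ in the direction $d_0$, and put $s_{j+1}=(s_j)^{d_{j+1}}$. Each step adds $1$ and then crosses a prong. So, for the meridian $\mu$ of $x$,
\[
s_{p(x)}=s_0+p(x)\pm u(\mu)=s_0+2r,\qquad\text{where } |2r-p(x)|\le1 .
\]
Since $0<r<p(x)$, we can choose real numbers
\[
0=t_0<t_1<\dots<t_{p(x)}=r\qquad\text{with } t_{j+1}-t_j<1 .
\]
Give the slot $s_j+2i$ the \emph{height} $t_j+i$. By \eqref{eq:back}, the height of $s^{d'}$ is always greater than that of $s$. For a generic choice the heights are distinct, and ordering by height satisfies the condition at $x$.

Fix one singular leaf $v$ with $p(v)\ge4$. There $2\le r\le p(v)-2$, so we can take $t_1=1/2$ and $t_2=1$, with the other $t_j$ generic. The only ties are then at integer heights, each shared by one slot in the direction $d_0$ and one in the direction $d_2$. Any way of breaking these ties satisfies the condition. Given a word $w\colon\Z/m\to\{0,2\}$, we put the slot in the direction $d_{w(i)}$ first at height $i$.

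It remains to make these choices equivariant. The stabilizer of a singular leaf $x$ is generated by an element $\gamma_x$ with $\nu(\gamma_x)=1$, which fixes every direction at $x$. It commutes with the operations $s\mapsto s^{d'}$, so it acts on all slots at $x$ by $s\mapsto s+2k_x$ for one integer $k_x$. Thus it preserves any order given by distinct heights. Replacing $u$ by $u-2k_v\nu$ changes neither $Y$ nor the conditions on $u$, and makes $k_v=0$. Then $\gamma_v$ also preserves the order at $v$.

Making the choices at one leaf in each orbit, we obtain a schedule for each word $w$. It is invariant under $\Gamma$ and under
\[
\sigma\colon\delta\mapsto\delta+2m .
\]

\subsection{The walk}
Fix $w$. Let $A$ be a finite subtree, subdivided into edges. A dart over an edge of $A$ ends at a vertex $x$, with a germ $s+1$ for a unique slot $s$. Define its \emph{successor} to be the dart beginning with the next slot after $s$, among the slots at $x$ that point into $A$. This is a bijection of the set of darts.

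Take a copy of the underlying edge for each dart, and attach the end of each to the beginning of its successor. The result is an oriented $1$-manifold $W_A$ with a map $c_A\colon W_A\to A$. It does not depend on the subdivision. Indeed, at an interior point of an edge the two directions are adjacent, so the next slot after $s$ is $s^{d'}$, and the dart simply continues.

\begin{lemma}\label{lem:walk}
Each $W_A$ is a line, in which the darts over any edge occur in the order $\dots,\delta,\delta+1,\dots$. For $A\subset A'$, collapsing the darts outside $A$ defines a continuous nondecreasing surjection $\pi\colon W_{A'}\to W_A$ with $c_A\circ\pi=r_A\circ c_{A'}$.
\end{lemma}

\begin{proof}
If $A$ is a single edge, the successor of $\delta$ is $\delta+1$. Suppose next that $A'$ is obtained by attaching an edge $e$ to $A$ at a vertex $x$. A dart $\delta$ leaving $x$ along $e$ has successor $\delta+1$, which returns to $x$. The walk then resumes with the next slot. So $W_{A'}$ is obtained from $W_A$ by inserting one pair $\delta,\delta+1$ for each new slot at $x$. Only finitely many new slots lie between two consecutive old ones. The lemma follows by induction, which may be started from any edge.
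\end{proof}

Let $W$ be the inverse limit of the lines $W_A$. The maps $c_A$ define a continuous map $c\colon W\to\hT$. By naturality, $\Gamma\times\langle\sigma\rangle$ acts on $W$ by order-preserving homeomorphisms. The map $c$ is $\Gamma$-equivariant and $\sigma$-invariant.

By Lemma \ref{lem:walk}, $\sigma$ moves every point of $W_A$ forward. For $t=(t_A)\in W$, the interval $[t,\sigma t]$ is the inverse limit of the arcs $[t_A,\sigma t_A]$ under monotone surjections, so it is an arc \cite{Cap}. Its translates form a locally finite cover of $W$. Hence $W$ is a line.

We identify $W$ with $\R$ so that $\sigma(t)=t+1$, write $\rho_w$ for the action of $\Gamma$, and put
\[
F_w=\iota\circ c\colon\R\to S^2 .
\]
This map is continuous, $1$-periodic and equivariant. Its image is closed and invariant, so it is onto. We drop the subscript $w$ when there is no ambiguity. The \emph{multiplicity} of $\eta\in S^2$ is the cardinality of $F^{-1}(\eta)/\Z$.

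\begin{lemma}\label{lem:fibers}
\begin{enumerate}[label=(\roman*)]
\item For $x\in T$, the set $F^{-1}(\iota(x))$ is in natural order-preserving bijection with the slots at $x$. The direction of a slot is determined by the image under $F$ of the interval from its point to the next.
\item A point of $\hT\smallsetminus T$ has at most $m$ preimages under $c$ modulo $\Z$.
\item The largest multiplicity is $pm$. It is attained at the image of each horizontal leaf with $p$ prongs, and only at images of leaves with $p$ prongs.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem:iota}, $F^{-1}(\iota(x))=c^{-1}(x)$. If $A$ contains $x$ and meets all directions at $x$, then $c_A^{-1}(x)$ consists of the initial points of the slots, in order. These bijections are compatible as $A$ grows, which gives the first claim.

The open interval following a slot in the direction $d$ is mapped by $c$ into $d$. Its projection to $W_A$ passes over a regular point $y$ in the interior of an edge. The only point $z\in\hT$ with $z_A=y$ is $y$ itself, so the image of the interval contains $y$. Since $\iota^{-1}(\iota(y))=\{y\}$, the direction $d$ is the unique one for which the $F$-image of the interval meets $\iota(d\cap T)$.

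(ii) Finitely many points of $c^{-1}(z)$ that are distinct modulo $\sigma$ remain so in $W_A$ for all large $A$. Fix such an $A$. Since $z\notin T$, there is $A'\supset A$ with $z_{A'}\notin A$. Then $z_{A'}$ is an endpoint of $A''=A\cup[z_A,z_{A'}]$, and it equals $z_{A''}$. The walk $W_{A''}$ visits an endpoint exactly $m$ times modulo $\sigma$.

(iii) By (i), the multiplicity of $\iota(x)$ is $m$ times the number of directions at $x$. By (ii) and Lemma \ref{lem:iota}, any other point $\eta$ has multiplicity at most $m\,|\psi^{-1}(\eta)|$. Now apply \ref{F2}.
\end{proof}

\subsection{Dynamics of the action}
The next lemma also appears, for minimal actions, in \cite[Section 3]{FMP}.

\begin{lemma}\label{lem:alternate}
Let $\gamma\ne1$. The preimages of $\gamma^+$ and of $\gamma^-$ alternate along $\R$. If $b=\sigma^k\rho(\gamma)$ has a fixed point, then its fixed points are exactly these preimages. Those of $\gamma^+$ are attracting and those of $\gamma^-$ are repelling.
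\end{lemma}

\begin{proof}
The set $E=F^{-1}(\{\gamma^+,\gamma^-\})$ is finite modulo $\Z$, is $b$-invariant, and contains $\fix(b)$. So if $b$ has a fixed point, then $\fix(b)=E$. For $t\notin E$, the points $b^n(t)$ then converge, as $n\to\pm\infty$, to the two ends of the component of $\R\smallsetminus E$ containing $t$. Their images $\gamma^nF(t)$ converge to $\gamma^\pm$. This proves all the claims when such a $b$ exists. In general one exists for some positive power of $\gamma$, because $E/\Z$ is finite.
\end{proof}

\begin{lemma}\label{lem:minimal}
The action of $\Gamma$ on $\R/\Z$ is minimal.
\end{lemma}

\begin{proof}
Otherwise, let $J$ be a complementary interval of a nonempty closed invariant set. Its stabilizer $H$ fixes the image in $S^2$ of an endpoint of $J$, so $H$ is trivial or cyclic.

Let $D\subset\HH^3$ be a compact set whose translates cover $\HH^3$. There is $\epsilon>0$ such that the endpoints of any geodesic meeting $D$ are at least $\epsilon$ apart. Distinct translates of $J$ are disjoint. By uniform continuity only finitely many of them, say $g_1J,\dots,g_nJ$, have image of diameter at least $\epsilon$.

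Let $\ell$ be a geodesic with both endpoints in $F(J)$. If $g\ell$ meets $D$, then $gJ=g_iJ$ for some $i$. Hence $\ell\subset H\cdot\bigcup_i g_i^{-1}D$, and the endpoints of $\ell$ lie in the limit set of $H$. So $F(J)$ has at most two points. This is impossible, since multiplicities are finite.
\end{proof}

Call $\eta\in S^2$ \emph{generic} if the geodesic rays ending at $\eta$ are dense in $T^1N$. By ergodicity of the geodesic flow, almost every point is generic. If $\eta$ is generic and $a\ne b$ are points of $S^2$, there are $g_n\in\Gamma$ with $g_n\eta\to a$ and $g_n\zeta\to b$ for all $\zeta\ne\eta$. To see this, move tangent vectors far along a ray to $\eta$ close to a tangent vector of the geodesic from $b$ to $a$.

The word $w$ is \emph{primitive} if its least period is $m$.

\begin{lemma}\label{lem:generic}
If $w$ is primitive, every generic point has multiplicity one.
\end{lemma}

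\begin{proof}
Say that disjoint sets $U,V\subset S^2$ \emph{alternate $k$ times} if there are
\[
a_1<b_1<\dots<a_k<b_k<a_1+1\qquad\text{with } F(a_i)\in U,\ F(b_i)\in V.
\]
If arbitrarily small neighborhoods of two distinct points alternate $k$ times, then so do the two points. Indeed, take $a_1\in[0,1]$ and pass to a limit. The inequalities stay strict because consecutive limit points have different images.

Let $r$ be the least multiplicity of a point $\gamma^+$, attained at $\gamma_0$. The pairs $(\gamma^+,\gamma^-)$ are dense in $S^2\times S^2$, and alternate $r$ times by Lemma \ref{lem:alternate}. So any two distinct points alternate $r$ times. On the other hand, $\gamma_0^+$ and $\gamma_0^-$ have neighborhoods $U$ and $V$ that do not alternate $r+1$ times.

Let $\eta$ be generic of multiplicity $k$. Between each two consecutive preimages of $\eta$, pick a point with another image. Some element of $\Gamma$ sends $\eta$ into $U$ and these $k$ images into $V$. So $k\le r$. It follows that every generic point has multiplicity exactly $r$, and that the fibers of any two generic points interleave.

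The preimage of the set of generic points is dense, by Lemma \ref{lem:minimal}. On it, let $\tau$ send each point to the next point of its fiber. Since fibers interleave, $\tau$ is an increasing bijection of this set. It extends to a homeomorphism of $\R$ with $F\circ\tau=F$ and $\tau^r=\sigma$.

By Lemma \ref{lem:fibers}(i), $\tau$ induces a permutation of the slots at $v$ that preserves their order and their directions. Since $\tau^r=\sigma$, the integer $r$ divides $m$ and this permutation is $s\mapsto s+2m/r$. So $w$ has period $m/r$, and $r=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CT}]
Take a primitive word of length $m$. The action on $\R/\Z$ lifts to $\R$, so it has Euler class zero. The other properties are Lemmas \ref{lem:fibers}(iii), \ref{lem:minimal} and \ref{lem:generic}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:flows}

We recall the construction of Fenley, Mann and Potrie. Let $\rho$ be a minimal action of $\Gamma$ on the circle, with a Cannon--Thurston map $F$. On the flat bundle $N_\rho=(\HH^3\times S^1)/\Gamma$, consider the flow that moves $(y,t)$ along the geodesic of $\HH^3\times\{t\}$ from $y$ to $F(t)$.

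\begin{theorem}[{\cite[Theorem 1.2 and Section 2]{FMP}}]\label{thm:FMP}
This is a topological Anosov flow. Its weak stable foliation is the horizontal foliation. In $\HH^3\times S^1$, its weak unstable leaves are the components of the unions of orbits with a common backward endpoint. If almost every point of $S^2$ has a single preimage under $F$, the flow is orbit equivalent to a smooth Anosov flow on $N_\rho$.
\end{theorem}

The smooth structure used in \cite[Section 4]{FMP} comes from a coordinate on the circle in which $\rho$ is $C^1$. So when the Euler class is zero, $N_\rho$ is diffeomorphic to $N\times S^1$.

By Section \ref{sec:walks}, each primitive word $w$ thus gives a smooth Anosov flow $\varphi_w$ on $N\times S^1$. We compute in its topological model. The universal cover is $\HH^3\times\R$, and the weak stable leaf space is the factor $\R$. So $\varphi_w$ is $\R$-covered. The orbit space is
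\[
\{(t,\eta)\in\R\times S^2:\ \eta\ne F_w(t)\}.
\]
The weak unstable leaves are the sets $J\times\{\eta\}$, where $J$ is a component of $\R\smallsetminus F_w^{-1}(\eta)$. An orbit equivalence preserves each of the two weak foliations, since they have different dimensions.

\begin{lemma}\label{lem:branching}
If $w$ is primitive of length $m$, then $\varphi_w$ has branching number $pm$.
\end{lemma}

\begin{proof}
The coordinate $\eta$ is continuous on the unstable leaf space. So two non-separated leaves have the form $J\times\{\eta\}$ and $J'\times\{\eta\}$. Let $t\in J$ and $t'\in J'$. The leaves that cross a given level form an open set, so some leaf crosses both levels $t$ and $t'$. Every leaf has length at most $1$, because $F$ is onto and $1$-periodic. Hence $|t-t'|<1$, and $J'$ is not a nontrivial integer translate of $J$. The size of a pairwise non-separated family is therefore at most the multiplicity of $\eta$, which is at most $pm$.

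Conversely, let $\eta$ have multiplicity $pm$. Take generic points $\eta_n\to\eta$. By Lemma \ref{lem:generic}, $F^{-1}(\eta_n)=t_n+\Z$. We may assume that $t_n\to t$, so that $F(t)=\eta$. The interval $(t,t+1)$ contains exactly $pm$ components $J$ of $\R\smallsetminus F^{-1}(\eta)$. The leaves $(t_n,t_n+1)\times\{\eta_n\}$ converge to each of the leaves $J\times\{\eta\}$.
\end{proof}

This already gives infinitely many commensurability classes. For the count, we recover the word from the flow.

\begin{lemma}\label{lem:count}
There is a constant $C$, depending only on $N$ and its fibration, such that each commensurability class contains $\varphi_w$ for at most $Cm$ primitive words $w$ of length $m$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of axes of the elements $\gamma_x$ with $p(x)=p$, and let $Z\subset S^2$ be the set of their endpoints. By Lemmas \ref{lem:fibers}(iii) and \ref{lem:alternate}, $Z$ is exactly the set of points of multiplicity $pm$, whatever the word. The family $\mathcal A$ is locally finite and $\Gamma$-invariant. So its stabilizer $\Gamma^+$ in $\mathrm{Isom}(\HH^3)$ is discrete, and contains $\Gamma$ with finite index.

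Suppose $\varphi_w$ and $\varphi_{w'}$ are commensurable, with $w$ and $w'$ of length $m$. Lifting the orbit equivalence gives an isomorphism between finite index subgroups of $\Gamma\times\langle\sigma\rangle$, and an equivariant homeomorphism $\Theta\colon\R\to\R$ between the stable leaf spaces. Dividing by the centers gives an isomorphism between finite index subgroups of $\Gamma$. By Mostow rigidity, it is conjugation by an isometry $g$.

The attracting fixed points of elements of $\Gamma\times\langle\sigma\rangle$ are dense in $\R$, by Lemma \ref{lem:minimal}. Each is also an attracting fixed point of an element of the finite index subgroup. By Lemma \ref{lem:alternate}, the identity
\begin{equation}\label{eq:conj}
F_{w'}\circ\Theta=g\circ F_w
\end{equation}
holds at these points, and hence everywhere.

Choose $\eta$ such that both $\eta$ and $g\eta$ are generic. Multiplicities can be counted between two consecutive preimages of these points. So \eqref{eq:conj} gives $gZ=Z$. Two nontrivial elements of $\Gamma$ with a common fixed point have the same axis, and $g$ commensurates $\Gamma$. It follows that $g$ preserves $\mathcal A$, that is, $g\in\Gamma^+$.

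By \eqref{eq:conj}, the word $w$ and the coset $g\Gamma$ determine $F_{w'}$ up to reparametrization. By Lemma \ref{lem:fibers}(i), they determine the sequence of directions of the slots at $v$, up to shift and reversal. The word $w'$ is read from the order of $d_0$ and $d_2$ between consecutive occurrences of $d_1$. So there are at most $2m[\Gamma^+:\Gamma]$ possibilities for $w'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are at least $2^{m-1}$ primitive words of length $m$. Apply Lemmas \ref{lem:branching} and \ref{lem:count}.
\end{proof}

\section{Application to hyperbolic-like actions}\label{sec:hyplike}

\begin{proof}[Proof of Theorem \ref{thm:hyplike}]
Take $m=1$, let $\rho$ be the action of Section \ref{sec:walks}, and twist it by the fibration class:
\[
\rho_n(\gamma)=\sigma^{n\nu(\gamma)}\rho(\gamma).
\]
The translation numbers satisfy $\mathrm t_n=\mathrm t_0+n\nu$.

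Suppose $\gamma\ne1$ fixes a point of $X$. Then $\nu(\gamma)\neq0$, and $\gamma^{\pm1}$ is represented by a closed orbit of the suspension flow of period $|\nu(\gamma)|$. So $\gamma$ is conjugate to an element whose word length is at most a constant times $|\nu(\gamma)|$. Hence there is $C_1$ with $|\mathrm t_0(\gamma)|\le C_1|\nu(\gamma)|$ for all such $\gamma$. From now on let $n>C_1$.

\smallskip\noindent\emph{The action is hyperbolic-like.}
Let $\gamma\ne1$ be such that $\rho_n(\gamma)$ has a fixed point. By Lemma \ref{lem:alternate}, it suffices to show that $\gamma^+$ has multiplicity one. If not, Lemmas \ref{lem:iota} and \ref{lem:fibers}(ii) show that $\psi^{-1}(\gamma^+)$ has more than one point. It is then the set of endpoints of a leaf, which $\gamma$ preserves. By \ref{F1}, $\nu(\gamma)\ne0$. So $\gamma$ or its inverse contracts this leaf, and fixes a point of $X$. But then $\mathrm t_n(\gamma)\ne0$, a contradiction.

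\smallskip\noindent\emph{The action is minimal.}
A finitely generated group acting non-minimally on $\R$ has either a closed discrete orbit or a unique exceptional minimal set \cite[Section 2.1]{Nav}. In the first case, the kernel of a homomorphism $\Gamma\to\Z$ fixes a point $t$, and hence fixes $F(t)$. This is impossible, as the kernel is nonelementary. In the second case, the minimal set is $\sigma$-invariant by uniqueness, contradicting Lemma \ref{lem:minimal}.

\smallskip\noindent\emph{There are infinitely many classes.}
The map $\sigma$ sends each attracting fixed point of an element to the next one, and these points are dense. So a conjugacy between $\rho_n$ and $\rho_{n'}\circ\alpha$, with $\alpha\in\mathrm{Aut}(\Gamma)$, takes $\sigma$ to $\sigma^{\pm1}$. It follows that $\mathrm t_n=\pm\mathrm t_{n'}\circ\alpha$. The $\mathrm t_n$ are distinct class functions and $\mathrm{Out}(\Gamma)$ is finite. So each equivalence class contains only finitely many of the $\rho_n$.

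\smallskip\noindent\emph{The actions are not of the known kinds.}
Suppose $\rho_n$ were conjugate into $\wt{\mathrm{PSL}}(2,\R)$. The same description of $\sigma$ would identify it with a generator of the center, so the action on $\R/\Z$ would be conjugate to a M\"obius action. But $\gamma_v$ acts nontrivially on $\R/\Z$ with at least four fixed points.

Finally, a closed $3$-manifold with an Anosov flow and fundamental group $\Gamma$ is homeomorphic to $N$. By \cite{BC,GL}, $N$ has finitely many Anosov flows up to orbit equivalence. So only finitely many of the $\rho_n$ can come from such flows, and we discard them.
\end{proof}

\end{document}
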